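\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbM}{\mathbb{M}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Finite-Entropy Approximation in Arbitrary $\mathrm{II}_1$ Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be any $\mathrm{II}_1$ factor with separable predual. We show that every unitary of $M$ can be approximated by unitaries of finite $1$-bounded entropy in the presence of $M$, much as a random variable can be approximated by finitely valued ones. This theorem and its method give the following:
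\begin{itemize}
\item $M$ is generated by an increasing sequence of irreducible subfactors $Q_k$ with $h(Q_k:M)<\infty$;
\item $M$ has a finite generating tuple with $\delta_0\leq 1$, so there is no $\mathrm{II}_1$ factor for which free entropy dimension is an invariant larger than $1$;
\item $L(\bbF_2)$ is generated by two subalgebras with diffuse intersection, each of which has $\delta_0\leq 1$ for \emph{every} finite generating tuple.
\end{itemize}
The last statement answers a question of Hayes, Jekel, and Kunnawalkam Elayavalli.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{intro}

Let $M$ be a $\mathrm{II}_1$ factor. There are two standard ways to measure how many matrix approximations $M$ has: Voiculescu's free entropy dimension $\delta_0(x)$ of a generating tuple $x$ \cite{Voiculescu1996}, and the $1$-bounded entropy $h(M)$ of Jung and Hayes \cite{Jung2007,Hayes2018}. Algebras with $h<\infty$ are called \emph{strongly $1$-bounded}. The next theorem gathers what we need to know about the two quantities (definitions are in Section \ref{entropy}).

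\begin{theorem}\label{known}
The following statements hold:
\begin{enumerate}
\item[i.] If $h(M)<\infty$, then $\delta_0(x)\leq1$ for every finite self-adjoint generating tuple $x$ of $M$. \cite{Jung2007} and \cite[Proposition A.16]{Hayes2018}
\item[ii.] If $Q_1,Q_2\subseteq M$ and $Q_1\cap Q_2$ is diffuse, then $h(Q_1\vee Q_2)\leq h(Q_1)+h(Q_2)$. \cite[Lemma A.12]{Hayes2018}
\item[iii.] $h(L(\bbF_2))=\infty$. Hence $L(\bbF_2)$ is not generated by two strongly $1$-bounded subalgebras with diffuse intersection. \cite{Jung2007}
\item[iv.] All interpolated free group factors, including $L(\bbF_\infty)$, are isomorphic. \cite{OpenAI2026}
\end{enumerate}
\end{theorem}

By (iv), $\delta_0(x)$ can change when the generators of $L(\bbF_2)$ are changed. This leaves the possibility that $\delta_0$ is a nontrivial invariant for some other factor, or at least that some factor has $\delta_0(x)>1$ for all generating tuples $x$. We show that neither ever happens.

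One can also turn the conclusion of (i) into a definition. Following \cite{HJK2021}, a finitely generated tracial von Neumann algebra has \emph{free entropy dimension at most $1$} if $\delta_0(x)\leq1$ for every finite self-adjoint generating tuple $x$. Hayes, Jekel, and Kunnawalkam Elayavalli point out that the permanence properties of strong $1$-boundedness are not known for this condition, and they single out the following problem.

\begin{question}[{\cite[Section 1.1]{HJK2021}}]\label{HJK}
Can $L(\bbF_2)$ be generated by two subalgebras of free entropy dimension at most $1$ whose intersection is diffuse?
\end{question}

In contrast with Theorem \ref{known}(iii), the answer is yes. Both results come from rounding an arbitrary unitary to a nearby one of finite entropy.\\

The rest of Section \ref{intro} contains preliminaries. Section \ref{equation} is about one equation in one unitary unknown. We show that it has solutions close to any given unitary, and that it has few matrix solutions. The main results are in Section \ref{results}:
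\begin{itemize}
\item in every separable $\mathrm{II}_1$ factor, the unitaries of finite entropy are dense (Theorem \ref{dense});
\item every separable $\mathrm{II}_1$ factor has generators whose entropy at scale $\eps$ is eventually below any prescribed function tending to infinity, and in particular generators with $\delta_0\leq1$ (Theorem \ref{generators});
\item $L(\bbF_2)$ is generated by an increasing sequence of strongly $1$-bounded subfactors, and Question \ref{HJK} has an affirmative answer (Theorem \ref{free_main}).
\end{itemize}

Several ingredients have precedents. That a small perturbation can move a long word to a prescribed value is, as we recall it, the central idea of \cite{OpenAI2026}. Cancelling an error by the quadratic term of a perturbation goes back to Nash \cite{Nash1954}, and we implement it by a discrete form of the free It\^o calculus \cite{BianeSpeicher1998}. Our count of matrix solutions follows Jung's scale-by-scale covering method \cite{Jung2016}; see also \cite{HJK2021,Shlyakhtenko2021}. Those three papers bound the entropy of algebras that come with relations or with rigidity. Here the algebra is arbitrary, and the relations have to be produced.

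\subsection{Notation and Conventions}\label{notation}

Every von Neumann algebra carries a faithful normal tracial state $\tau$, and \emph{separable} refers to the predual. We write $U(M)$ for the unitary group, $E_B$ for the trace-preserving conditional expectation onto $B$, and $\bbM_N$ for the $N\times N$ matrices with normalized trace $\tr$. The distance between two tuples is the largest $\|\cdot\|_2$-distance between corresponding entries. For a unitary $u$, put
\[
    d(u)=\min_{\zeta\in\bbT}\|u-\zeta1\|_2\leq\sqrt2 .
\]
The hyperfinite $\mathrm{II}_1$ factor is $R=\bigotimes_1^\infty\bbM_2$. For $K=2^k$, the first $k$ tensor factors form $\bbM_K\subseteq R$. Circular elements satisfy $\tau(c^*c)=1$. The generators of $\bbF_n$ are $\sigma_1,\dots,\sigma_n$. If $g=(g_1,\dots,g_n)$ is a tuple of unitaries and $s\in\bbF_n$, then $g_s$ denotes the corresponding word in $g$.

\subsection{Entropy Relative to a Hyperfinite Subfactor}\label{entropy}

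For a finite set $F\subseteq M$ and $\delta>0$, an \emph{$(F,\delta)$-microstate} is a map $\theta:F\to\bbM_N$ with $\|\theta(a)\|\leq\|a\|$ which preserves all joint $*$-moments of degree at most $1/\delta$ up to an error less than $\delta$. For a finite tuple $x$ in $M$, let
\[
    h_\eps(x:M)=\inf_{F\supseteq x,\ \delta>0}\ \limsup_{N\to\infty}\frac1{N^2}\log\cov_\eps^{\mathrm{orb}}\{\theta(x):\theta\text{ an $(F,\delta)$-microstate in }\bbM_N\}.
\]
Here $\cov_\eps$ is the least number of sets of diameter at most $\eps$ in a cover, and the superscript means that distances are minimized over unitary conjugation. For $Q\subseteq M$, the \emph{$1$-bounded entropy of $Q$ in the presence of $M$} is $h(Q:M)=\sup h_\eps(x:M)$, the supremum being over $\eps>0$ and finite tuples $x$ in $Q$. One sets $h(M)=h(M:M)$, and then $h(Q:M)\leq h(Q)$. See \cite{Hayes2018} and the appendix of \cite{HJK2023}. We agree that a cover has at least one member. This replaces the value $-\infty$ by $0$, which is harmless because we only prove upper bounds.

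Jung's covering formula for $\delta_0$ \cite{Jung2003a}, together with the fact that $U(\bbM_N)$ has $\eps$-nets of size $(C/\eps)^{N^2}$ in operator norm \cite{Szarek1982}, gives
\begin{equation}\label{delta0}
    \delta_0(x)\leq 1+\limsup_{\eps\to0}\frac{h_\eps(x:M)}{\log(1/\eps)}
\end{equation}
for every finite self-adjoint tuple $x$ generating $M$.\\

Now suppose that $R\subseteq M$. Fix maps $\theta_N^0:R\to\bbM_N$ which, for each finite $F\subseteq R$ and $\delta>0$, restrict to $(F,\delta)$-microstates for all large $N$. Let $\Theta_N(F,\delta)$ be the set of $(F,\delta)$-microstates with $\|\theta(a)-\theta^0_N(a)\|_2<\delta$ for $a\in F\cap R$. As in \cite{Jung2007,Hayes2018}, it is convenient to use
\[
    H_\eps(x)=\inf_{F\supseteq x,\ \delta>0}\ \limsup_{N\to\infty}\frac1{N^2}\log\cov_\eps\{\theta(x):\theta\in\Theta_N(F,\delta)\},\qquad H(x)=\sup_{\eps>0}H_\eps(x).
\]
No unitary conjugation is allowed here. These numbers depend on the ambient algebra $M$, which we suppress.

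\begin{lemma}\label{rules}
Let $x,x'$ be finite tuples in $M\supseteq R$.
\begin{enumerate}
\item[i.] $h_\eps(x:M)\leq H_\eps(x)$.
\item[ii.] $H_\eps(x,x')\leq H_\eps(x)+H_\eps(x')$, and $H_\eps(x)=0$ if $x$ lies in $R$.
\item[iii.] Let $\Phi$ be a tuple of $*$-polynomials with coefficients in $R$, or of exponentials of such. Suppose that $\Phi$ is $\Lambda$-Lipschitz for $\|\cdot\|_2$ on the relevant operator norm balls, in all tracial algebras and for all coefficients within the same norm bounds. If $\|x'-\Phi(x)\|_2\leq\eta$ and $\eps'>\Lambda\eps+2\eta$, then $H_{\eps'}(x')\leq H_\eps(x)$.
\item[iv.] If $x_1,x_2,\dots$ are finite tuples and $Q=W^*(R,x_1,x_2,\dots)$, then $H(x')\leq\sum_jH(x_j)$ for all $x'$ in $Q$. Hence $h(Q:M)\leq\sum_jH(x_j)$.
\item[v.] If $x$ consists of $m$ unitaries commuting with $\bbM_K$, then $H_\eps(x)\leq 2mK^{-2}\log(1+8/\eps)$.
\end{enumerate}
\end{lemma}

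\begin{proof}
Any two good enough microstates for $R$ are almost unitarily conjugate, which gives (i). For (ii), intersect the covers. In (iii), every good enough microstate satisfies $\|\theta(x')-\Phi(\theta(x))\|_2\leq\eta+o(1)$, where the coefficients of $\Phi$ are replaced by their images under $\theta^0_N$. Statement (iv) follows from (i)--(iii) and the density of polynomials.

For (v), correct the images of the matrix units of $\bbM_K$ under $\theta_N^0$ to exact matrix units. If $u$ is a unitary commuting with $\bbM_K$, $F$ is large, $\delta$ is small, and $N$ is large, then
\begin{equation}\label{block}
    \theta(u)\text{ is arbitrarily close to }(1_K\otimes U)\oplus0\text{ for some }U\in U(\bbM_{N'}).
\end{equation}
The decomposition depends only on $N$, and $N'/N\to1/K$. The $\|\cdot\|_2$-unit ball of $\bbM_{N'}$ is covered by $(1+8/\eps)^{2N'^2}$ balls of radius $\eps/4$.
\end{proof}

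\subsection{Sources of Free Independence}

Every separable $\mathrm{II}_1$ factor $M$ contains a copy of $R$ which is \emph{irreducible}, meaning $R'\cap M=\mathbb C1$ \cite{Popa1981}. All intermediate von Neumann algebras are then irreducible subfactors. In a tracial free product $R*B$, the first free factor is irreducible \cite{Popa1983}.

\begin{theorem}[\cite{Popa1995,Popa2014}]\label{popa}
Let $R\subseteq M$ be irreducible and let $\omega$ be a free ultrafilter on $\mathbb N$. For every separable von Neumann subalgebra of $M^\omega$, there is a Haar unitary in $R^\omega$ which is free from it.
\end{theorem}

By iteration and functional calculus, if $M$ is separable then $R^\omega$ contains an infinite free family of Haar unitaries and circular elements which is free from $M$.

Recall that if $c$ is circular and free from $D$, then the $D$-valued moments of $c$ are given by the free Wick formula, with
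\[
    E_D(cac^*)=E_D(c^*ac)=\tau(a)1,\qquad E_D(cac)=0\qquad(a\in D).
\]
Conversely, these moments characterize circular elements free from $D$. The same holds for free circular families, with the mixed covariances equal to zero. Computing covariances gives the following classical fact.

\begin{lemma}[\cite{Voiculescu1990,Dykema1994}]\label{compress}
Let $\bbM_K\subseteq D$ have matrix units $e_{ij}$, and let $S$ be a free circular family which is free from $D$. Then the elements $\sqrt K\sum_le_{li}ce_{jl}$, for $c\in S$ and $1\leq i,j\leq K$, form a free circular family. It is free from $\bbM_K'\cap D$, and together with this algebra it generates $\bbM_K'\cap W^*(D,S)$.
\end{lemma}

\section{Some Results on a Single Equation}\label{equation}

Throughout this section $n\geq3$ is odd. For unitaries $y,g_1,\dots,g_n$, define
\[
    w_g(y)=(g_1yg_1^*)(g_2yg_2^*)\cdots(g_nyg_n^*),\qquad b_i=(g_1yg_1^*)\cdots(g_{i-1}yg_{i-1}^*)\,g_i .
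\]
We call $b=(b_1,\dots,b_n)$ the \emph{prefixes} of $(y,g)$. For every unitary $u$,
\begin{equation}\label{variation}
    w_g(uy)=(b_1ub_1^*)\cdots(b_nub_n^*)\,w_g(y).
\end{equation}
The equation of interest is $w_g(y)\in\bbT1$. More generally, we solve $w_g(y)\in\bbT v$ for a given unitary $v$.

\subsection{Free Systems}

\begin{definition}
A \emph{free system} $(B,g)$ in a tracial von Neumann algebra consists of a von Neumann subalgebra $B$ and unitaries $g_1,\dots,g_n$ normalizing $B$, such that $E_B(g_s)=0$ for all $e\neq s\in\bbF_n$.
\end{definition}

For example, if $g$ is a tuple of free Haar unitaries which is free from $B_0$, then the conjugates $g_sB_0g_s^*$ generate an algebra $B$ such that $(B,g)$ is a free system. If $(B,g)$ is a free system and $u_1,\dots,u_n\in U(B)$, then $(B,(u_ig_i)_i)$ is one as well. In particular, the $u_ig_i$ are free Haar unitaries. This applies to the prefixes of $(y,g)$ for every $y\in U(B)$.

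\begin{lemma}\label{enlarge}
Let $(B,g)$ be a free system, let $y\in U(B)$, and let $b$ be the prefixes of $(y,g)$. Let $c$ be circular and free from $D=W^*(B,g)$. Then the elements $c_s=b_scb_s^*$, $s\in\bbF_n$, form a free circular family which is free from $B$. If $B'$ is the algebra they generate with $B$, then $(B',g)$ is a free system.
\end{lemma}

\begin{proof}
For $a\in B$ we have $E_D(c_sac_{s'}^*)=\tau(b_s^*ab_{s'})b_sb_{s'}^*=\delta_{s,s'}\tau(a)1$, and likewise for $c_s^*ac_{s'}$. The Wick formula gives the first assertion, and it also gives $E_D(B')\subseteq B$. Thus $\tau(xg_s)=\tau(E_D(x)g_s)=0$ for $x\in B'$ and $s\neq e$. Finally, $b_i$ normalizes $B'$, and $g_i\in U(B)b_i$.
\end{proof}

\subsection{Almost Balanced Functions on a Tree}

For a function $a:\bbF_n\to B$ and $f\in\bbF_n$, write
\[
    a_{f,i}=a(\sigma_i^{-1}f),\qquad \Omega_f=\sum_{i<j}\left(a_{f,i}a_{f,j}^*-a_{f,j}a_{f,i}^*\right).
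\]
In Section \ref{solving}, the sums $\sum_ia_{f,i}$ will govern the first-order change of $w_g(y)$, and the $\Omega_f$ will govern the second-order change. The next lemma makes the former small and prescribes the latter.

\begin{lemma}\label{tree}
Let $L\in\mathbb N$ and $\eta>0$. Let $T_f\in B$, $f\in\bbF_n$, be self-adjoint with $\|T_f\|\leq2\pi$ and $\|T_f\|_2\leq\eta$. Then there is a finitely supported $a:\bbF_n\to B$ such that:
\begin{enumerate}
\item[i.] $\Omega_f=2\mathrm i\,\kappa_fT_f$ for all $f$, where $\kappa_f\geq0$ and $\sum_f\kappa_f=1$;
\item[ii.] $\sum_s\|a(s)\|_2^2\leq18\,\eta L^{1/2}/n$;
\item[iii.] $\sum_f\|\sum_ia_{f,i}\|_2^2\leq8\,\eta L^{-3/2}$;
\item[iv.] $\sum_s\|a(s)\|$ is bounded by a constant depending only on $n$, $L$, and $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $n=2m+1$. Take two copies of $\bbF_n$, whose elements we call \emph{sites} and \emph{faces}, and join the site $s$ to the face $\sigma_is$ by an edge labelled $i$. The resulting graph is an $n$-regular forest. We work in the component of the site $e$, rooted at $e$, and set $a=0$ elsewhere. Sites at distance $2l$ from the root and faces at distance $2l+1$ have \emph{level} $l$. There are $n(2m)^{2l}$ faces of level $l$, and $n(2m)^{2l-1}$ sites of level $l\geq1$.

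Each face has one parent site and $2m$ children. List the children by their labels in cyclic order, starting just after the label of the parent. Give the first $m$ of them the sign $+1$ and the others the sign $-1$.

Put $\alpha^2=2\eta/(n\sqrt L)$. We define $A(s)\in B$ recursively, starting with $A(e)=\alpha1$. If $f$ has level $l$ and its parent carries the value $A$, set
\[
    D_f=\frac{2\mathrm i}{nL}\,T_f(A^*)^{-1}\ \text{ if }L\leq l<2L,\qquad D_f=0\ \text{ otherwise},
\]
and give a child of $f$ with sign $\pm1$ the value $A\pm D_f$. Since $D_fA^*$ is skew-adjoint,
\[
    (A\pm D_f)(A\pm D_f)^*=AA^*+D_fD_f^*.
\]
By induction $A(s)A(s)^*\geq\alpha^2 1$. As $B$ is finite, $A(s)$ is invertible with $\|A(s)^{-1}\|\leq1/\alpha$, so the recursion makes sense. At most $L$ nonzero increments occur along any ray, and therefore
\begin{equation}\label{mass}
    \|A(s)\|_2^2\leq\alpha^2+L\left(\frac{2\eta}{nL\alpha}\right)^2=\frac{4\eta}{n\sqrt L}.
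\end{equation}
Let $\varphi_l=\max\{0,\min\{l/L,\,1,\,3-l/L\}\}$ and $\rho_l=(-2m)^{-l}$. For a site $s$ of level $l$, define
\[
    a(s)=\varphi_l\,\rho_l\,A(s).
\]
Statement (iv) is clear from the recursion. The sum of $\rho_l^2$ over the sites of level $l\geq1$ is $n/2m\leq3/2$, and fewer than $3L$ levels contribute. So \eqref{mass} gives (ii).

Let $f$ be a face of level $l$ whose parent carries $A$. The signs of its children cancel, so
\[
    \sum_ia_{f,i}=(\varphi_l-\varphi_{l+1})\rho_lA .
\]
The sum of $\rho_l^2$ over the faces of level $l$ is $n$. Also $|\varphi_l-\varphi_{l+1}|=1/L$ for $2L$ values of $l$, and it vanishes for the others. Thus \eqref{mass} gives (iii).

It remains to compute $\Omega_f$. If $l\notin[L,2L)$, then all the $a_{f,i}$ are real multiples of $A$, so $\Omega_f=0$. Suppose $L\leq l<2L$. Then $\sum_ia_{f,i}=0$, which implies that $\Omega_f$ is unchanged by a cyclic permutation of the labels. So we may list the parent first. The terms involving the parent add up to zero, again because $\sum_ia_{f,i}=0$. Two children of the same sign carry equal values and contribute nothing. The remaining $m^2$ pairs give
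\[
    \Omega_f=\frac{m^2\rho_l^2}{4m^2}\Big((A+D_f)(A-D_f)^*-(A-D_f)(A+D_f)^*\Big)
    =\frac{\rho_l^2}{2}\left(D_fA^*-AD_f^*\right)=2\mathrm i\,\frac{\rho_l^2}{nL}\,T_f .
\]
The numbers $\kappa_f=\rho_l^2/(nL)$ add up to $1$ over these faces, which proves (i).
\end{proof}

\subsection{Solving the Equation}\label{solving}

\begin{theorem}\label{solve}
Let $(B,g)$ be a free system, and let $c_1,c_2,\dots$ be a free circular family which is free from $W^*(B,g)$. Let $\widetilde B$ be generated by $B$ and all the $g_sc_lg_s^*$. Then $(\widetilde B,g)$ is a free system, and for all $y,v\in U(B)$ there exists $y'\in U(\widetilde B)$ such that $w_g(y')\in\bbT v$ and
\[
    \|y'-y\|_2\leq\frac{100}{\sqrt n}\,d(w_g(y)v^*)^{1/3}<\frac{120}{\sqrt n}.
\]
\end{theorem}

\begin{proof}
The first assertion follows from Lemma \ref{enlarge}. Put $d=d(w_g(y)v^*)$, and assume $d>0$. We will use finitely many of the $c_l$ to find a unitary $y^+$ with
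\begin{equation}\label{round}
    d(w_g(y^+)v^*)\leq d/2,\qquad\|y^+-y\|_2\leq19\,d^{1/3}/\sqrt n .
\end{equation}
Repeating this with unused circular elements gives a Cauchy sequence. Its limit has the required properties, because $19/(1-2^{-1/3})<100$.

Take the principal logarithm of the best scalar multiple of $w_g(y)v^*$ and subtract its trace. This gives $w_g(y)v^*=\zeta e^{\mathrm iT}$, where $\zeta\in\bbT$ and $T\in B$ is self-adjoint, with
\[
    \tau(T)=0,\qquad\|T\|\leq2\pi,\qquad0<\eta:=\|T\|_2\leq\pi d/2 .
\]
Let $L=\lceil(256/\eta)^{2/3}\rceil$, so that $\sqrt L\leq7\eta^{-1/3}$. Let $S$ be a large integer and $t=S^{-1/2}$. We construct $y_0=y,y_1,\dots,y_S$, using one new circular element at each step. The element $T$ stays fixed throughout. Constants implicit in $O(\cdot)$ depend only on $n$ and $\eta$.

Suppose $y_p\in U(B_p)$ has been constructed, where $B\subseteq B_p$ and $(B_p,g)$ is a free system. Let $b$ be the prefixes of $(y_p,g)$, and let $c$ be an unused circular element. Apply Lemma \ref{tree} in $B_p$ with $T_f=b_f^*Tb_f$, and put
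\[
    \xi=\sum_sb_s\,a(s)\,c\,b_s^*,\qquad k=\xi+\xi^*,\qquad y_{p+1}=e^{\mathrm itk}y_p .
\]
Let $B_{p+1}$ be the algebra given by Lemma \ref{enlarge}. By Lemma \ref{tree}(iv), $\|k\|=O(1)$. Set $k_i=b_ikb_i^*$ and $\bar k=\sum_ik_i$. In the notation of Lemma \ref{enlarge},
\[
    b_i\xi b_i^*=\sum_f(b_fa_{f,i}b_f^*)\,c_f .
\]
Writing $E=E_{B_p}$, we get $E(k)=E(k_i)=0$ and
\[
    E(k_ik_j)=\sum_fb_fa_{f,i}a_{f,j}^*b_f^*+\sum_f\tau(a_{f,j}a_{f,i}^*)1 .
\]
Hence Lemma \ref{tree}(i) gives
\[
    E\Big(\sum_{i<j}[k_i,k_j]\Big)=\sum_f\big(b_f\Omega_fb_f^*-\tau(\Omega_f)1\big)=2\mathrm iT,
\]
while Lemma \ref{tree}(ii) and (iii) give
\[
    \|k\|_2^2\leq36\,\eta\sqrt L/n\leq252\,\eta^{2/3}/n,\qquad\|\bar k\|_2^2\leq16\,\eta L^{-3/2}\leq\eta^2/16 .
\]

By \eqref{variation}, $w_g(y_{p+1})=Vw_g(y_p)$, where, in operator norm,
\[
    V=e^{\mathrm itk_1}\cdots e^{\mathrm itk_n}=1+\mathrm it\bar k-\frac{t^2}2\bar k^2-\frac{t^2}2\sum_{i<j}[k_i,k_j]+O(t^3).
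\]
Thus $E(V)=1-\frac{t^2}2E(\bar k^2)-\mathrm it^2T+O(t^3)$. Consider the unitaries
\[
    X_p=\overline\zeta\,w_g(y_p)\,v^*\,e^{-\mathrm i(1-pt^2)T}\in B_p .
\]
We have $X_0=1$ and $X_{p+1}=VX_pe^{\mathrm it^2T}$. The two terms of order $t^2$ that involve $T$ cancel under the trace, so
\[
    \tau(X_{p+1})=\tau\big(E(V)X_pe^{\mathrm it^2T}\big)=\tau(X_p)-\frac{t^2}2\tau(\bar k^2X_p)+O(t^3).
\]
Now $|\tau(\bar k^2X_p)|\leq\|\bar k\|_2^2$. Summing over the $S=t^{-2}$ steps, we obtain
\[
    d(w_g(y_S)v^*)^2\leq\|X_S-1\|_2^2=2-2\re\tau(X_S)\leq\eta^2/16+O(t).
\]
In the same way, $\tau(y_{p+1}y^*)=\tau(y_py^*)-\frac{t^2}2\tau(k^2y_py^*)+O(t^3)$, and so
\[
    \|y_S-y\|_2^2\leq252\,\eta^{2/3}/n+O(t).
\]
Since $\pi/8<1/2$ and $\sqrt{252}\,(\pi/2)^{1/3}<19$, the unitary $y^+=y_S$ satisfies \eqref{round} when $S$ is large.
\end{proof}

\subsection{Counting the Solutions}

\begin{definition}
For $\gamma>0$, a pair $(y,g)$ is a \emph{$\gamma$-solution} if $d(w_g(y))<\gamma$ and its prefixes satisfy $|\tau(b_s)|<\gamma$ for all $e\neq s\in\bbF_n$ of length at most $1/\gamma$.
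\end{definition}

When $v=1$, the pair $(y',g)$ in Theorem \ref{solve} is a $\gamma$-solution for every $\gamma>0$. The next result says that, once a solution is known to accuracy $r$, it costs little entropy to know it to any better accuracy.

\begin{theorem}\label{count}
There is a constant $C_n$ with the following property. For every $\eps\in(0,2]$ there exists $\gamma=\gamma(n,\eps)>0$ such that, whenever $(y_1,g),\dots,(y_m,g)$ are $\gamma$-solutions in $M\supseteq R$ whose entries commute with $\bbM_K$, the tuple $y=(y_1,\dots,y_m)$ satisfies
\[
    H_\eps(y,g)\leq H_r(y)+H_\gamma(g)+C_n\,m\,K^{-2}\,r^{1/4}\qquad(\eps\leq r\leq2).
\]
\end{theorem}

\begin{proof}
The letter $C$ denotes constants depending only on $n$. We require $\gamma\leq\eps$, and impose two further conditions on $\gamma$ below. Choose $\zeta_l\in\bbT$ with $\|w_g(y_l)-\zeta_l\|_2<\gamma$.

Intersect an $r$-cover for $\theta(y)$ with a $\gamma$-cover for $\theta(g)$. This accounts for the terms $H_r(y)+H_\gamma(g)$. By \eqref{block}, we may replace the microstates by unitaries $Y_l,G_i\in\bbM_{N'}$. On each member of the cover, $G$ has diameter at most $2\gamma$ and $Y_l$ has diameter at most $2r$. Moreover $\|w_G(Y_l)-\zeta_l\|_2<2\gamma$, and nontrivial words of length at most $1/\gamma$ in the prefixes of $(Y_l,G)$ have trace less than $2\gamma$ in modulus. Fix $l$ and drop it from the notation.

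We claim that, for $\eps/2\leq\rho\leq4$, a set of such pairs $(Y,G)$ on which $Y$ has diameter at most $\rho$ can be split into at most $\exp(C\rho^{1/4}N'^2)$ sets on which $Y$ has diameter at most $\rho/2$. The theorem follows by applying the claim, for each $l$, to $\rho=2r,r,r/2,\dots$ until the diameter is at most $\eps/2$.

A volume bound always gives a splitting into $9^{2N'^2}$ sets. So we may assume $\rho^{1/4}\leq1/(16n^2)$. Fix a pair $(Y,G)$ in the set, with prefixes $B_i$, and let $J=\sum_i\Ad(B_i)$, acting on the Hilbert space $\bbM_{N'}$. For any pair $(Y',G')$ in the set, write $Y'=(1+\Delta)Y$ and $\Delta_i=B_i\Delta B_i^*$. Then $\|\Delta\|_2\leq\rho$. By \eqref{variation},
\[
    \Big\|\prod_i(1+\Delta_i)-1\Big\|_2=\|w_G(Y')-w_G(Y)\|_2\leq(4n+4)\gamma .
\]
Each $1+\Delta_i$ is unitary, so the Cauchy--Schwarz inequality gives
\[
    \Big\|\prod_i(1+\Delta_i)-1-J\Delta\Big\|_1=\Big\|\sum_i\Big(\prod_{j<i}(1+\Delta_j)-1\Big)\Delta_i\Big\|_1\leq\frac{n^2\rho^2}2 .
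\]
Requiring $(4n+4)\gamma\leq n^2\eps^2/8$, we conclude that $\|J\Delta\|_1\leq n^2\rho^2$.

Put $\lambda=\rho^{1/2}$. Write $J\Delta=Z_1+Z_2$, where $Z_1$ contains the singular values larger than $n^2\rho^2/\lambda$ and $Z_2$ contains the others. Then
\[
    \operatorname{rank}Z_1\leq\lambda N',\qquad\|Z_1\|_2\leq n\rho,\qquad\|Z_2\|_2\leq\big(\|Z_2\|\,\|Z_2\|_1\big)^{1/2}\leq n^2\rho^{7/4}\leq\lambda\rho/16 .
\]

Next, the normalized trace of $\Ad(U)$ is $|\tr U|^2$. So, as $\gamma\to0$, the moments of $J^*J$ tend uniformly to the numbers of closed walks of even length at a vertex of the $n$-regular tree. The spectral measure of that tree has a bounded density \cite{Kesten1959}. Let $\Pi$ be the spectral projection of $|J|$ for $[0,\lambda]$. Since $\lambda\geq(\eps/2)^{1/2}$, we can choose $\gamma$, depending only on $n$ and $\eps$, so that $\operatorname{rank}\Pi\leq C\lambda N'^2$.

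Now split our set so that on each piece $\Pi\Delta$ has diameter at most $\rho/4$ and $Z_1$ has diameter at most $\lambda\rho/8$. The first requirement needs $\exp(C\lambda N'^2)$ pieces. The second needs $(C/\lambda)^{C\lambda N'^2}$ pieces, by the standard covering bound for matrices of small rank \cite[Lemma 3.1]{CandesPlan2011}. The product is at most $\exp(C\rho^{1/4}N'^2)$. If $\Delta$ and $\Delta'$ come from the same piece, then $\|J(\Delta-\Delta')\|_2\leq\lambda\rho/4$. Therefore $\|(1-\Pi)(\Delta-\Delta')\|_2\leq\rho/4$, and so $\|\Delta-\Delta'\|_2\leq\rho/2$. This proves the claim.
\end{proof}

\section{Approximation Results}\label{results}

\subsection{The Case of an Arbitrary Factor}

In this subsection and the next, $M$ is a separable $\mathrm{II}_1$ factor, $R\subseteq M$ is irreducible, and $H$ is computed in $M$. Theorem \ref{solve} then produces exact solutions only in $M^\omega$, and an approximate solution controls the entropy only down to some positive scale. We therefore solve a sequence of equations, and arrange that each solution is nearly determined by the previous one.

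\begin{lemma}\label{step}
For every odd $n\geq3$ and every $r>0$, there exists $t=t(n,r)>0$ with the following property. For all $z\in U(M)$ and $\gamma>0$, there are $y\in U(M)$ and $g\in U(R)^n$ such that $(y,g)$ is a $\gamma$-solution,
\[
    \|y-z\|_2<200/\sqrt n,\qquad\text{and}\qquad H_r(y)\leq H_t(z).
\]
\end{lemma}

The point is that $t$ depends on neither $z$ nor $\gamma$.

\begin{proof}
Fix $\eta>0$ with $100\,\eta^{1/3}<\min\{80,r/4\}$. Consider first a unitary $z$ of arbitrary distribution, Haar unitaries $g_1,\dots,g_n$, and circular elements $c_1,c_2,\dots$, all free from each other. By Theorem \ref{solve}, the algebra generated by the $g_szg_s^*$ and the $g_sc_lg_s^*$ contains a unitary $y'$ with $w_g(y')\in\bbT1$ and $\|y'-z\|_2<120/\sqrt n$. Approximate a self-adjoint logarithm of $y'$ by a formally self-adjoint $*$-polynomial $P$ in these generators. Then $\Phi(z,g,c)=e^{\mathrm iP}$ satisfies
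\begin{equation}\label{open}
    \|\Phi(z,g,c)-z\|_2<120/\sqrt n,\qquad d\big(w_g(\Phi(z,g,c))\big)<\eta .
\end{equation}
For fixed $\Phi$, \eqref{open} is an open condition on the distribution of $z$, and the probability measures on $\bbT$ form a compact set. So there is a finite list of expressions $\Phi$ such that, for every $z$, one of them satisfies \eqref{open}. Let $\Lambda\geq1$ be a common $\|\cdot\|_2$-Lipschitz constant for them in the variable $z$, valid in all tracial algebras when $\|z\|,\|g_i\|\leq1$ and $\|c_l\|\leq2$. Set $t=r/(4\Lambda)$.

Now let $z\in U(M)$. By Theorem \ref{popa}, we can realize $g$ and $c$ in $R^\omega$, free from $M$. Choose $\Phi$ from the list so that \eqref{open} holds. It involves only finitely many of the $c_l$. Apply Theorem \ref{solve} to the unitary $\Phi(z,g,c)$, using the remaining $c_l$. We get $y\in U(M^\omega)$ such that $(y,g)$ is a $\gamma$-solution,
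\[
    \|y-\Phi(z,g,c)\|_2<r/4,\qquad\text{and}\qquad\|y-z\|_2<200/\sqrt n .
\]
These are finitely many strict inequalities. They therefore hold for suitable terms of representing sequences, with $y\in U(M)$, $g_i\in U(R)$, and $c_l\in R$ of norm at most $2$. Since $\Lambda t+2(r/4)<r$, Lemma \ref{rules}(iii) gives $H_r(y)\leq H_t(z)$.
\end{proof}

\begin{theorem}\label{dense}
The unitaries $y$ with $H(y)<\infty$ are $\|\cdot\|_2$-dense in $U(M)$. Each of them satisfies $h(W^*(R,y):M)<\infty$.
\end{theorem}

\begin{proof}
Let $y_0\in U(M)$ and $\delta>0$. For $k\geq1$, choose odd integers $n_k\geq3$ with $\sum_k200/\sqrt{n_k}<\delta$, and then numbers $0<r_k\leq2^{-k}$ with $C_{n_k}r_k^{1/4}\leq2^{-k}$. Put
\[
    t_0=t(n_1,r_1),\qquad t_k=\min\{r_k,\,t(n_{k+1},r_{k+1})\}\quad(k\geq1).
\]
Given $y_{k-1}$, apply Lemma \ref{step} with $n_k$, $r_k$, and $\gamma=\gamma(n_k,t_k)$ to obtain $y_k$. The accompanying tuple $g$ lies in $R$, so $H_\gamma(g)=0$. Theorem \ref{count}, with $m=K=1$, gives
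\[
    H_{t_k}(y_k)\leq H_{r_k}(y_k)+2^{-k}\leq H_{t_{k-1}}(y_{k-1})+2^{-k}.
\]
Hence $H_{t_k}(y_k)\leq H_{t_0}(y_0)+1$ for all $k$, and the right side is finite by Lemma \ref{rules}(v).

The $y_k$ converge to a unitary $y$ with $\|y-y_0\|_2<\delta$. Given $\eps>0$, choose $k$ with $t_k+2\|y-y_k\|_2<\eps$. By Lemma \ref{rules}(iii),
\[
    H_\eps(y)\leq H_{t_k}(y_k)\leq H_{t_0}(y_0)+1 .
\]
Thus $H(y)<\infty$. The last assertion is Lemma \ref{rules}(iv).
\end{proof}

\begin{corollary}\label{chain}
Every separable $\mathrm{II}_1$ factor $M$ is generated by an increasing sequence of irreducible subfactors $Q_k$ with $h(Q_k:M)<\infty$.
\end{corollary}

\begin{proof}
Take a dense sequence $(y_j)$ in $U(M)$ with $H(y_j)<\infty$, and let $Q_k=W^*(R,y_1,\dots,y_k)$. Then apply Lemma \ref{rules}(iv).
\end{proof}

\subsection{Generators of Free Entropy Dimension One}

We do not claim the next lemma as new. To our recollection, density of relative generators is the main step in a 2026 preprint of OpenAI on the generator problem. We include a proof because it is immediate from Theorem \ref{solve}.

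\begin{lemma}\label{one_unitary}
For every finite set $X\subseteq M$ and $\delta>0$, there exists $y\in U(M)$ such that each element of $X$ is within $\delta$ of a $*$-polynomial in $y$ with coefficients in $R$.
\end{lemma}

\begin{proof}
We may assume that $X$ consists of unitaries. For $v\in X$, the set of $y$ that work for $v$ is open, so it suffices to show that it is dense. Let $z\in U(M)$. Use Theorem \ref{popa} to find $g$ and $c$ in $R^\omega$ which are free from $M$, and apply Theorem \ref{solve} to the free system generated by the conjugates $g_sMg_s^*$. Passing to representing sequences, we get $y\in U(M)$, $g\in U(R)^n$, and $\zeta\in\bbT$ with $\|y-z\|_2<120/\sqrt n$ and $\|\zeta w_g(y)-v\|_2<\delta$. Here $n$ can be arbitrarily large.
\end{proof}

\begin{theorem}\label{generators}
Let $M$ be a separable $\mathrm{II}_1$ factor, and let $\psi$ be any function with $\psi(\eps)\to\infty$ as $\eps\to0$. Then $M$ is generated by a tuple $x$ of four self-adjoint elements such that
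\[
    h_\eps(x:M)\leq\psi(\eps)\quad\text{for all sufficiently small }\eps .
\]
In particular, $M$ has a finite generating tuple with $\delta_0(x)\leq1$.
\end{theorem}

\begin{proof}
Choose mutually orthogonal projections $p_k\in R$, with $p_k$ minimal in $\bbM_{2^k}$. Let $X_1\subseteq X_2\subseteq\cdots$ be finite sets whose union is $\|\cdot\|_2$-dense in $M$. Regard the elements of $X_k$ as $2^k\times2^k$ matrices over $p_kMp_k$, and apply Lemma \ref{one_unitary} to their entries and the irreducible inclusion $p_kRp_k\subseteq p_kMp_k$. This gives $z_k\in U(p_kMp_k)$ such that each element of $X_k$ is at distance less than $1/k$ from a $*$-polynomial in $z_k$ with coefficients in $R$.

The same holds for every contraction close enough to $z_k$. Applying Theorem \ref{dense} near $z_k+(1-p_k)$, we find $y_k\in U(M)$ with $H(y_k)<\infty$ such that it holds for $p_ky_kp_k$.

Let $\Sigma_k=\sum_{j\leq k}H(y_j)$. Choose positive numbers $a_k$ decreasing to $0$ such that $\psi(\eps)\geq\Sigma_k$ whenever $\eps\leq2a_k$. Let $r_1,r_2$ be self-adjoint generators of $R$, and put
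\[
    z=\sum_ka_k\,p_ky_kp_k,\qquad x=(\re z,\im z,r_1,r_2).
\]
Then $W^*(x)$ contains $R$ and every $p_ky_kp_k$, so it equals $M$. The tuple $x$ is within $a_{k+1}$ of a tuple in $W^*(R,y_1,\dots,y_k)$. So if $2a_{k+1}<\eps\leq2a_k$, Lemma \ref{rules} gives
\[
    h_\eps(x:M)\leq H_\eps(x)\leq\Sigma_k\leq\psi(\eps).
\]
For the last assertion, take $\psi(\eps)=|\log\eps|^{1/2}$ and use \eqref{delta0}.
\end{proof}

\begin{remark}
If $M$ embeds in $R^\omega$, then $\delta_0(x)\geq1$ for every generating tuple \cite{Jung2003b}, so the least value of $\delta_0$ is exactly $1$. Theorem \ref{generators} also shows that Jung's condition is sharp. Boundedness of $h_\eps(x:M)$ as $\eps\to0$ is independent of the generators, whereas every growth condition tending to infinity is met by some generators of every factor.
\end{remark}

\subsection{The Case of Free Group Factors}

Theorem \ref{dense} bounds the entropy of $Q=W^*(R,y)$ only in the presence of $M$, because the auxiliary unitaries $y_k$ need not lie in $Q$. For Question \ref{HJK} we need to bound $h(Q)$ itself. In a free product we can solve the equation exactly, but the tuple $g$ then has entropy of its own. We deal with this by making the $g_i$ solutions of further equations, at ever smaller cost.

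\begin{theorem}\label{absolute}
Let $M=B*R*L(\bbF_\infty)$, where $B$ is a tracial von Neumann algebra. Let $v_1,\dots,v_m\in U(B)$ and $\delta>0$. Then there is a subfactor $R\subseteq Q\subseteq M$ such that:
\begin{enumerate}
\item[i.] $Q$ contains unitaries $y_l$ with $\|y_l-v_l\|_2<\delta$, $1\leq l\leq m$;
\item[ii.] $Q$ is generated by $R$, the $y_l$, and one more element;
\item[iii.] $h(Q)<\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: a model.} Let $n'\leq n$, with $n\geq3$ odd. Let $g_1,\dots,g_n,z_1,\dots,z_{n'}$ be Haar unitaries and $c_1,c_2,\dots$ be circular, all free from each other. The $z_ig_i^*$ are free from $g$, so their conjugates give a free system. Applying Theorem \ref{solve} to each of them in turn, we obtain $u_1,\dots,u_{n'}\in W^*(g,z,c)$ such that:
\begin{itemize}
\item $(u_ig_i^*,g)$ is a $\gamma$-solution for every $\gamma>0$;
\item $\|u_i-z_i\|_2<120/\sqrt n$;
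\item $u_1,\dots,u_{n'}$ are free Haar unitaries.
\end{itemize}
The last property holds because the $u_ig_i^*$ lie in the algebra of a single free system. Fix one such tuple for each pair $(n',n)$. For any other family $(g,z,c)$ with the same joint distribution, write $u(g,z,c)$ for the corresponding tuple. Approximation by polynomials shows that $u(g,z,c)$ is uniformly $\|\cdot\|_2$-continuous in $g$, among such families, with a modulus depending only on $(n',n)$.\\

\emph{Step 2: a tower.} Let $3\leq n_1<n_2<\cdots$ be odd and let $K_1<K_2<\cdots$ be powers of $2$, both to be specified. Write $L(\bbF_\infty)=W^*(S_0,S_1,\dots)$, where the $S_j$ are disjoint infinite parts of a free circular family. For $j\geq1$, let
\[
    P_j=\bbM_{K_j}'\cap W^*(R,S_j,S_{j+1},\dots),
\]
and let $\mathcal U_j$ be the set of $n_j$-tuples of free Haar unitaries in $P_j$. It is $\|\cdot\|_2$-closed. By Lemma \ref{compress}, $P_j$ contains a free family consisting of an $n_j$-tuple $z^{(j)}$ of Haar unitaries and a sequence $c^{(j)}$ of circular elements, which is free from $P_{j+1}\subseteq P_j$. So Step 1 provides maps
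\[
    \Psi_j:\mathcal U_{j+1}\to\mathcal U_j,\qquad\Psi_j(g)=u(g,z^{(j)},c^{(j)}).
\]
They satisfy $\|\Psi_j(g)-z^{(j)}\|_2<120/\sqrt{n_{j+1}}$, and the modulus of continuity of $\Psi_j$ depends only on $(n_j,n_{j+1})$. For $j\leq J$, put
\[
    u^{(j,J)}=\Psi_j\circ\cdots\circ\Psi_{J-1}(z^{(J)}).
\]

Choose $n_1$ with $120/\sqrt{n_1}<\delta$. Given $n_1,\dots,n_J$, choose $n_{J+1}$ so large that
\[
    \|u^{(j,J+1)}-u^{(j,J)}\|_2\leq2^{-J}\qquad(j\leq J).
\]
This is possible by the uniform continuity of $\Psi_1,\dots,\Psi_{J-1}$, and the choice does not depend on the $K_j$. The limits $u^{(j)}=\lim_Ju^{(j,J)}$ belong to $\mathcal U_j$ and satisfy $u^{(j)}=\Psi_j(u^{(j+1)})$.

The tuple $u^{(1)}$ is free from $W^*(B,S_0)$. So Theorem \ref{solve}, with circular elements from $S_0$, gives unitaries $y_l$ with $\|y_l-v_l\|_2<\delta$ such that $(y_l,u^{(1)})$ is a $\gamma$-solution for every $\gamma$. Let
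\[
    Q=W^*(R,y_1,\dots,y_m,u^{(1)},u^{(2)},\dots).
\]
This is a factor, because $R\subseteq M$ is irreducible, and it satisfies (i).\\

\emph{Step 3: the entropy.} We now compute $H$ in $Q$. Put $\gamma_j(\eps)=\gamma(n_{j+1},\eps/3)$. Apply Theorem \ref{count} with $r=2$ to the unitaries $u^{(j)}_i(u^{(j+1)}_i)^*$ and the tuple $u^{(j+1)}$. All of these lie in $Q$ and commute with $\bbM_{K_j}$. Since $H_2$ vanishes on tuples of unitaries, Lemma \ref{rules}(iii) gives
\begin{equation}\label{recursion}
    H_\eps(u^{(j)})\leq H_{\gamma_j(\eps)}(u^{(j+1)})+2n_jC_{n_{j+1}}K_j^{-2}.
\end{equation}
For $j<J$, let $\eps_{j,J}=\gamma_{J-1}\circ\cdots\circ\gamma_j(1/J)$. These numbers depend only on the sequence $(n_j)$. We can therefore choose the $K_J$ so large that, for all $J$,
\[
    \frac{n_J}{K_J}\leq2^{-J},\qquad\frac{2n_JC_{n_{J+1}}}{K_J^2}\leq4^{-J},\qquad\frac{2n_J}{K_J^2}\log\Big(1+\frac8{\eps_{j,J}}\Big)\leq\frac1J\quad(j<J).
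\]
Iterating \eqref{recursion} from $j$ to $J$ and then using Lemma \ref{rules}(v), we get
\[
    H_{1/J}(u^{(j)})\leq\sum_{i\geq j}4^{-i}+\frac1J .
\]
Letting $J\to\infty$ gives $H(u^{(j)})\leq2\cdot4^{-j}$. One more application of Theorem \ref{count} gives
\[
    H(y_1,\dots,y_m)\leq H(u^{(1)})+2mC_{n_1}.
\]
Now (iii) follows from Lemma \ref{rules}(iv).

Finally, $\sum_jn_j/K_j\leq1$, so there are mutually orthogonal projections $e_{j,i}$, $1\leq i\leq n_j$, with $e_{j,i}$ minimal in $\bbM_{K_j}$. Since $u_i^{(j)}$ commutes with $\bbM_{K_j}$, it belongs to $W^*(R,e_{j,i}u_i^{(j)})$. Thus (ii) holds with the element $\sum_{j,i}e_{j,i}u_i^{(j)}$.
\end{proof}

The next lemma is essentially the way \cite[Section 4]{HJK2021} treats direct sums of property (T) factors.

\begin{lemma}\label{sum}
Let $A=\bigoplus_kA_k$ be a direct sum of strongly $1$-bounded $\mathrm{II}_1$ factors, with any faithful normal tracial state. Then $\delta_0(x)\leq1$ for every finite self-adjoint generating tuple $x$ of $A$.
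\end{lemma}

\begin{proof}
Let $x$ have $m$ entries. Let $q$ be the unit of $A_1\oplus\cdots\oplus A_l$, and let $A_0=Aq\oplus D$, where $D\subseteq A(1-q)$ is diffuse and abelian. By \cite[Proposition A.13(i)]{Hayes2018}, $h(A_0:A)\leq h(A_0)<\infty$. This number bounds the orbital covering exponent of $(xq,q)$ at every scale.

Within one member of a fine cover, the microstates can be conjugated so that their values on $(xq,q)$ nearly agree. Their values on $x(1-q)$ are then close to self-adjoint matrices supported under one projection, whose trace is close to $\tau(1-q)$. A volume bound gives
\[
    h_\eps(x:A)\leq h(A_0)+m\,\tau(1-q)^2\log(C/\eps)
\]
for small $\eps$, where $C$ depends only on $x$. By \eqref{delta0}, $\delta_0(x)\leq1+m\,\tau(1-q)^2$. Let $l\to\infty$.
\end{proof}

We can now answer Question \ref{HJK}.

\begin{theorem}\label{free_main}
The following statements hold:
\begin{enumerate}
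\item[i.] $L(\bbF_2)$ is generated by an increasing sequence of strongly $1$-bounded irreducible subfactors.
\item[ii.] $L(\bbF_2)=R\vee A$, where $R$ is a hyperfinite subfactor, $A$ is finitely generated, $R\cap A$ is diffuse, and both $R$ and $A$ have free entropy dimension at most $1$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{known}(iv) and \cite{Dykema1994}, $L(\bbF_2)$ is isomorphic to $M=R*L(\bbF_\infty)$.

(i) Apply Theorem \ref{absolute} with $\delta=1/k$, with $v_1,\dots,v_k$ the first $k$ generators of $\bbF_\infty$, and with $B=W^*(v_1,\dots,v_k)$. Call the resulting subfactor $Q^{(k)}$. The subfactors $Q_k=Q^{(1)}\vee\cdots\vee Q^{(k)}$ contain $R$ and generate $M$. They are strongly $1$-bounded by Theorem \ref{known}(ii).\\

(ii) Choose $p_k$ and $X_k$ as in the proof of Theorem \ref{generators}, and note that $\sum_kp_k=1$. Regard the elements of $X_k$ as matrices over $p_kMp_k$. By Lemma \ref{compress},
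\[
    p_kMp_k=p_kRp_k*L(\bbF_\infty).
\]
So their entries can be approximated as well as we like in $p_kRp_k*B$, where $B=L(\bbF_l)$ is generated by the first $l$ generators for some large $l$. By Theorem \ref{known}(iv), $B$ is generated by two unitaries $v_1,v_2$. Approximate the entries by $*$-polynomials in $v_1,v_2$ with coefficients in $p_kRp_k$, and apply Theorem \ref{absolute} in $p_kMp_k$ with $m=2$ and $\delta$ small. We obtain a strongly $1$-bounded factor
\[
    p_kRp_k\subseteq A_k\subseteq p_kMp_k
\]
such that each element of $X_k$ is within $1/k$ of $W^*(R,A_k)$. Moreover $A_k$ is generated by $p_kRp_k$ and three more elements, hence by eight self-adjoint contractions.

Let $A=\bigoplus_kA_k$. It is generated by the eight direct sums of these contractions together with $\sum_k2^{-k}p_k$. We have $R\vee A=M$, and $R\cap A$ contains the diffuse algebra $\bigoplus_kp_kRp_k$. The algebra $A$ has free entropy dimension at most $1$ by Lemma \ref{sum}. So does $R$, by Theorem \ref{known}(i).
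\end{proof}

\begin{remark}
By Theorem \ref{known}(ii) and (iii), the algebra $A$ above has $h(A)=\infty$. So the indecomposability theorem for $L(\bbF_2)$ really needs strong $1$-boundedness. It fails for free entropy dimension at most $1$, even when one of the two subalgebras is hyperfinite.
\end{remark}

Two natural problems are not decided by our arguments.

\begin{question}
In Corollary \ref{chain}, can one always arrange that $h(Q_k)<\infty$?
\end{question}

\begin{question}
Can the algebra $A$ in Theorem \ref{free_main}(ii) be chosen to be a factor?
\end{question}

\end{document}
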